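# Chiral gapped states as exact PEPS of finite bond dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a Gaussian fermionic PEPS of finite bond dimension on $\mathbb Z^2$ which is the unique ground state of a gapped quadratic Hamiltonian with Chern number $\pm1$. Its correlations and the couplings of the Hamiltonian are $O(e^{-r/\log^2 r})$. The PEPS is a state sum for a Pfaffian functional, in which the number of labels on a cut grows with the size of the cut. The tensors vary from site to site, as the theorem of Dubail and Read requires. The construction gives superconductors and Chern insulators of every Chern number.

## 1. Introduction

A projected entangled pair state (PEPS) is the contraction of a lattice of local tensors whose virtual indices have bounded dimension [VC, KSVC]. Non-chiral topological phases, such as the string-net phases, contain exact PEPS. It has been a long-standing question whether a PEPS can be a gapped chiral state, with rapidly decaying correlations; see [CGP, CPSV].

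Dubail and Read [DR] and Wahl, Tu, Schuch and Cirac [WTSC] found Gaussian PEPS with nonzero Chern number. Their correlations decay as a power law, and the gapped Hamiltonians available for them have power-law hopping. Dubail and Read proved that this is unavoidable for translation-invariant Gaussian PEPS. Interacting chiral PEPS also show long-range tails [YWTSC, HVPV].

Further no-go theorems exclude chirality for commuting projector Hamiltonians [KF] and for states with a strict entropic area law [LLMS]. Exact tensor networks for chiral states are known when the bond dimension is infinite [BC, NHCS]. These results have supported the expectation that finite bond dimension itself is incompatible with a gapped chiral state. We show that it is not.

Our construction resembles the Alterfold construction of Feng and Liu [FL], which builds on [L]. They turn a functional on labeled spheres into a state sum by cutting along cells and summing over labels, with dual bases on codimension-one cuts. They assume that each cut carries finitely many labels. We work with the functional
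$$Z(x_1,\dots,x_{2m})=\operatorname{Pf}\Big(\frac1{x_a-x_b}\Big)$$
on marked points of the Riemann sphere. It is the weak-pairing wave function of a $p+ip$ superconductor [RG]. Here a cut carries infinitely many labels. We keep finitely many on each cut, more on larger cuts, and prove that the omitted labels amount to a small local change of the state. No theorem of [FL] is needed.

Fix a function $w$ which is admissible in the sense of Definition 2.1, for example $w(r)=r/\log^2(r+e^2)$. This is the type of decay that occurs in the automorphic equivalence of gapped phases [BMNS]. Let $\Lambda_n$ be the square of side $3^n$ centered at the origin. A pure quasi-free state $\omega_P$ is described by a projection $P$, and the norm $\|P\|_w$ measures decay at the rate $e^{-w(r)}$.

**Main Theorem.** *There is a Gaussian fermionic PEPS on $\mathbb Z^2$, with one physical mode per site and finite bond dimension, with the following properties.*

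1. *Its contractions on the squares $\Lambda_n$, with vacuum boundary conditions, converge after normalization to a pure quasi-free state $\omega_P$.*
2. *We have $\|P\|_w<\infty$. In particular the two-point functions are $O(e^{-w(r)})$.*
3. *The state $\omega_P$ is the unique ground state of a quadratic Hamiltonian $H_P$ with gap $1$ and couplings $O(e^{-w(r)})$.*
4. *The Chern number of $P$ is $\pm1$.*

The functional $Z$ defines a translation-invariant $p+ip$ state with projection $P_0$. The PEPS lies in the phase of this state.

**Comparison Theorem.** *For every $\varepsilon>0$ the PEPS can be chosen so that $\|P-P_0\|_w<\varepsilon$, and so that $H_P$ and $H_{P_0}$ are joined by a $\|\cdot\|_w$-continuous path of Hamiltonians with gap $1$.*

The tensors depend on the site, which the definition of a PEPS allows [VC]. The decay is slightly slower than exponential, and $H_P$ does not have finite range. We do not decide whether a translation-invariant non-Gaussian example exists, or whether exponential decay can be reached.

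Several ingredients are borrowed. The truncation is the fast multipole method of Greengard and Rokhlin [GR], with a level-dependent order as in Sauter [S]. Replacing multipoles by point sources is standard in that subject [YBZ]. Placing different scales on disjoint lattice lines is the device by which Barthel, Kliesch and Eisert convert a MERA into a PEPS [BKE]. Approximate multiscale networks for chiral states were studied in [SM, LM].

The new step is Proposition 5.2. The error in the pairing kernel decays only polynomially. It can nevertheless be absorbed by a transformation of the fermions which is close to the identity and decays almost exponentially.

Section 2 fixes conventions. Section 3 introduces the reference state and its labels. Section 4 constructs the PEPS, and Section 5 proves the two theorems. Section 6 treats Chern insulators and Schmidt ranks. Two elementary lemmas are proved in the appendix.

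## 2. Quasi-free states and fermionic PEPS

We identify $\mathbb Z^2$ with $\mathbb Z[i]\subset\mathbb C$. The Euclidean norm is $|x|$ and the maximum norm is $\|x\|_\infty$.

### 2.1 Locality

**Definition 2.1 (Admissible).** A function $w:[0,\infty)\to[0,\infty)$ with $w(0)=0$ is *admissible* if it is nondecreasing, subadditive, and $\int_1^\infty w(r)r^{-2}\,dr<\infty$.

An admissible function satisfies $\sum_j w(3^j)3^{-j}<\infty$ and $w(r)=o(r)$. Adding $\log(1+r)$ preserves admissibility and strengthens both theorems. We therefore assume
$$w(r)\ge\log(1+r).\tag{1}$$

For a kernel $M(x,y)$ with scalar or $2\times2$ matrix entries, put
$$\|M\|_w=\sum_{z\in\mathbb Z^2}e^{w(|z|)}\sup_x\|M(x+z,x)\|.$$
By subadditivity, the kernels of finite norm form a Banach algebra $\mathfrak B_w$. The norm is invariant under transposes and adjoints, and it dominates the operator norm on $\ell^2$. Every exponentially decaying kernel lies in $\mathfrak B_w$.

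### 2.2 Quasi-free states

Let $c_x,c_x^\dagger$ be fermionic operators and $\mathcal K=\ell^2(\mathbb Z^2)\oplus\ell^2(\mathbb Z^2)$. Put
$$\gamma(a,b)=\sum_x(a_xc_x+b_xc_x^\dagger),\qquad\Gamma(a,b)=(\bar b,\bar a).$$
Then $\gamma(v)^*=\gamma(\Gamma v)$ and $\{\gamma(v)^*,\gamma(v')\}=\langle v,v'\rangle$.

**Definition 2.2.** A closed subspace $V\subset\mathcal K$ is *Lagrangian* if $V^\perp=\Gamma V$. Equivalently, $V$ is its own annihilator for the bilinear form
$$B\big((a,b),(a',b')\big)=\sum_x(a_xb'_x+b_xa'_x).$$

Let $P$ be the orthogonal projection onto a Lagrangian subspace $V$. There is a unique state $\omega_P$ with $\omega_P(\gamma(v)^*\gamma(v))=0$ for all $v\in V$. It is a pure Fock state, it obeys Wick's rule, and
$$\omega_P(\gamma(v)^*\gamma(v'))=\langle v,(1-P)v'\rangle;$$
see [A].

With $e_i$ the standard basis of $\mathcal K$, define the formal Hamiltonian
$$H_P=\sum_i\gamma(Pe_i)^*\gamma(Pe_i).$$
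Its couplings are the matrix entries of $P$.

**Lemma 2.3.** *If $P\in\mathfrak B_w$, then $\omega_P$ is the unique ground state of $H_P$, and the gap is $1$.*

*Proof.* For $v\in V$ we have $[H_P,\gamma(v)]=-\gamma(v)$. The ground state condition $\omega(X^*[H_P,X])\ge0$, applied to $X=\gamma(v)$, forces $\omega=\omega_P$. In the Fock representation of $\omega_P$, the dynamics is generated by the number operator. ∎

Let $U$ be multiplication by $(x-x_0)/|x-x_0|$, where $x_0=(1+i)/2$. For $P\in\mathfrak B_w$, the commutator $[U,P]$ is the norm-convergent sum of its diagonals. Each diagonal tends to zero at infinity, so the commutator is compact.

**Definition 2.4.** The *Chern number* $\nu(P)$ is the Fredholm index of $PUP+1-P$.

It is constant along continuous paths of projections in $\mathfrak B_w$. For a translation-invariant $P$ it is, up to a conventional sign, the Chern number of the Bloch bundle. For a Fermi projection it is the Hall conductance in units of $e^2/h$ [BES, ASS].

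### 2.3 Fermionic PEPS

**Definition 2.5.** Place at most $\chi$ virtual modes on each edge of $\mathbb Z^2$. Each mode has a Grassmann variable $\bar\eta$ at one end of the edge and a variable $\eta$ at the other. Each site $v$ also has a physical variable $\theta_v$. A *fermionic PEPS* of bond dimension $2^\chi$ is a family of even polynomials $T_v$ in the variables at $v$. It is *Gaussian* if each $T_v$ is the exponential of a quadratic form.

To contract it on a finite set $\Lambda$, set the variables on edges leaving $\Lambda$ to zero and compute
$$\int\prod d\bar\eta\,d\eta\,e^{-\bar\eta\eta}\ \prod_{v\in\Lambda}T_v .$$
Then replace each $\theta_x$ by $c_x^\dagger$ and apply the result to the vacuum.

**Definition 2.6.** A *linear circuit* consists of directed wires, each lying on an edge, and a quadratic form $q_v$ at each site. A wire leaving $v$ carries a linear combination of $\theta_v$ and the values on the wires entering $v$. These dependencies must be acyclic. The form $q_v$ is quadratic in the same quantities.

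The *output on $\Lambda$* is $\sum_{v\in\Lambda}q_v$, evaluated after all wires not contained in $\Lambda$ are set to zero.

**Lemma 2.7.** *A linear circuit with at most $\chi$ wires per edge defines a Gaussian PEPS of bond dimension $2^\chi$. Its contraction on $\Lambda$ is the exponential of the output on $\Lambda$.*

*Proof.* Give wire $i$ the variable $\bar\eta_i$ at its tail and $\eta_i$ at its head. Let $\ell_i$ be the linear form that it carries, and put
$$T_v=\exp\Big(q_v+\sum_{i\text{ leaving }v}\bar\eta_i\ell_i\Big).$$
If $\ell$ is odd and independent of $\eta,\bar\eta$, then
$$\int d\bar\eta\,d\eta\,e^{-\bar\eta(\eta-\ell)}F(\eta)=F(\ell).$$
Integrate the wires in order of dependence. Each integration substitutes the value of one wire. ∎

## 3. The Pfaffian functional

### 3.1 The reference state

Put $g(x,y)=1/(x-y)$ for $x\ne y$, and $g(x,x)=0$. We use the Fourier transform $\hat a(k)=\sum_xa_xe^{-ik\cdot x}$ and write $\kappa=k_1+ik_2$.

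**Lemma 3.1.** *The numbers $g(x,0)$ are the Fourier coefficients of an odd function $\hat g\in L^1(\mathbb T^2)$ which is real analytic away from $0$. Near $0$, the difference $\hat g-2\pi/(i\kappa)$ is real analytic.*

The proof is in the appendix. Let $V_0\subset\mathcal K$ consist of the pairs $(a,b)$ with $\hat b=\hat g\hat a$, and let $P_0$ be its projection.

**Proposition 3.2.** *The space $V_0$ is Lagrangian, the kernel of $P_0$ decays exponentially, and $\nu(P_0)=\pm1$.*

*Proof.* The fiber of $V_0$ at $k$ is spanned by $(1,\hat g(k))$. Since $\hat g$ is odd, the fiber of $\Gamma V_0$ is spanned by $(-\overline{\hat g(k)},1)$. This is the orthogonal complement.

Near $k=0$, the vector $(\kappa,\kappa\hat g)$ is a nonvanishing real analytic frame. Hence $P_0(k)$ is real analytic on the whole torus, which gives exponential decay.

The first coordinate is a section of the dual line bundle. It vanishes only at $k=0$, where it equals $\kappa$ in this frame. The Chern number is therefore $\pm1$. ∎

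Let $\mathcal D$ be the Banach space of sequences $a$ with $\sum_x(1+|x|)|a_x|<\infty$ and $\sum_xa_x=0$.

**Lemma 3.3.** *The map $a\mapsto(a,ga)$ is continuous from $\mathcal D$ to $V_0$ and has dense image.*

*Proof.* For $a\in\mathcal D$ we have $|\hat a(k)|\le|k|\,\|a\|_{\mathcal D}$. Thus $\hat g\hat a$ is bounded by a constant times $\|a\|_{\mathcal D}$, which proves continuity. Smooth functions supported away from $0$ are Fourier transforms of elements of $\mathcal D$, and they are dense in $L^2\big((1+|\hat g|^2)\,dk\big)$. ∎

### 3.2 Sources and labels

**Definition 3.4.** A *source* is a finite linear combination of functionals $f\mapsto f^{(m)}(z_0)$ on holomorphic functions. Its *support* is the set of points $z_0$ that occur. A *lattice source* is a finite combination of point evaluations $\delta_x$ with $x\in\mathbb Z^2$.

A source $\mu$ has *size $(M,a)$ about $c$* if it is supported in the disc $|z-c|\le a$ and
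$$|\mu((z-c)^m)|\le Ma^m\qquad\text{for all }m\ge0.$$
We write $\mu\equiv_p\mu'$ if $\mu$ and $\mu'$ agree on polynomials of degree less than $p$.

By the binomial theorem, size $(M,a)$ about $c$ implies size $(M,a+|c-c'|)$ about $c'$. A lattice source $\alpha$ supported in $|z-c|\le a$ has size $(\|\alpha\|_1,a)$ about $c$.

For sources with disjoint supports, define
$$\langle\mu,\mu'\rangle=(\mu\otimes\mu')\Big(\frac1{z-z'}\Big).$$
Throughout, $\lambda=3/4$.

**Lemma 3.5.** *Let $\mu_1,\mu_2$ have size $(M,a)$ about $c$, and let $\mu_1',\mu_2'$ have size $(M,a)$ about $c'$. Suppose that $|c-c'|\ge1$ and $2a\le\lambda|c-c'|$. If $\mu_1\equiv_p\mu_2$ and $\mu_1'\equiv_p\mu_2'$, then*
$$|\langle\mu_1,\mu_1'\rangle-\langle\mu_2,\mu_2'\rangle|\le8M^2\lambda^p.$$

*Proof.* Put $u=z-c$ and $u'=z'-c'$. The series
$$\frac1{z-z'}=\sum_{n\ge0}\frac{(u'-u)^n}{(c-c')^{n+1}}\tag{2}$$
converges uniformly on a neighborhood of the product of the two discs. The $n$-th term contributes at most $M^2\lambda^n$ to either pairing, and the terms with $n<p$ contribute equally. The difference is at most $2M^2\sum_{n\ge p}\lambda^n=8M^2\lambda^p$. ∎

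Taylor's formula
$$\mu(f)=\sum_{m\ge0}\mu((z-c)^m)\,\frac{f^{(m)}(c)}{m!}$$
is our dual-basis relation for a cut around $c$. The integers $m$ label the fermionic modes on the cut.

The next lemma, proved in the appendix, realizes any prescribed low labels by a lattice source.

**Lemma 3.6.** *Let $p\ge1$, $R\ge10p$, $c\in\mathbb C$ and $b\in\mathbb C^p$. There is a lattice source $\sigma$, supported in $|z-c|\le R+1$, such that*
$$\sigma((z-c)^m)=R^mb_m\quad(0\le m<p),\qquad\|\sigma\|_1\le2\|b\|_2 .$$

## 4. The state sum

### 4.1 Truncation

Put
$$s_j=3^j,\qquad\rho_j=s_j/\sqrt2,\qquad p_j=\lceil120\,w(s_j)\rceil .$$
The sequence $p_j$ is nondecreasing and $\sum_jp_j/s_j<\infty$. Fix $J\ge2$ so large that
$$\sum_{j\ge J}p_j/s_j\le\tfrac1{10}.\tag{3}$$
We will increase $J$ in Section 5.

A *box of level $j$* is a square $Q$ of $s_j\times s_j$ sites with center $c_Q\in s_j\mathbb Z^2$. Each box is the union of nine children. Let $Q_j(x)$ be the box of level $j$ containing $x$, and let $c_j(x)$ be its center. Then
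$$|x-c_j(x)|\le\rho_j,\qquad|c_{j+1}(x)-c_j(x)|\le\sqrt2\,s_j=\rho_{j+1}-\rho_j.\tag{4}$$

**Definition 4.1.** Two boxes of level $j$ are *separated* if $\|c_Q-c_{Q'}\|_\infty\ge2s_j$. If $j\ge J$, they are *partners* if they are separated and their parents are not.

A pair of sites is *far* if their boxes of level $J$ are separated, and *near* otherwise.

Boxes which are not separated have parents which are not separated. Hence a far pair $x,y$ has a unique level $j=j(x,y)\ge J$ at which its boxes are partners. At this level,
$$\|c_j(x)-c_j(y)\|_\infty\le5s_j,\qquad|x-y|<9s_j.\tag{5}$$
A near pair satisfies $\|x-y\|_\infty<2s_J$.

**Definition 4.2 (Truncated kernel).** For a box $Q$ of level $j$, define
$$(\tau_Q\mu)(f)=\sum_{m<p_j}\mu((z-c_Q)^m)\,\frac{f^{(m)}(c_Q)}{m!}.$$
Put $\mu_x^{J-1}=\delta_x$, and $\mu_x^j=\tau_{Q_j(x)}\mu_x^{j-1}$ for $j\ge J$. Define
$$\tilde g(x,y)=\begin{cases}g(x,y)&\text{if }x,y\text{ is near},\\ \langle\mu_x^j,\mu_y^j\rangle&\text{if }x,y\text{ is far and }j=j(x,y).\end{cases}$$

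The kernel $\tilde g$ is antisymmetric.

**Lemma 4.3.** *If $j\ge J$ and $J-1\le k\le j$, then $\mu_x^k$ has size $(1,\rho_j)$ about $c_j(x)$. Moreover $\mu_x^j\equiv_{p_J}\delta_x$, and $\mu_x^j\equiv_{p_k}\mu_x^k$ for $J\le k\le j$.*

*Proof.* The map $\tau_Q$ keeps the moments of order less than $p_j$ about $c_Q$ and sets the others to zero. It therefore preserves size $(1,\rho_j)$ about $c_Q$. The first assertion follows by induction from (4). The others hold because $p_j$ is nondecreasing. ∎

### 4.2 The tensor network

**Proposition 4.4.** *There is a Gaussian PEPS of finite bond dimension whose contraction on $\Lambda_n$, for every $n\ge J$, is*
$$\Psi_n=\exp\Big(\tfrac12\sum_{x,y\in\Lambda_n}\tilde g(x,y)\,c_x^\dagger c_y^\dagger\Big)|0\rangle .$$

*Proof.* We construct a linear circuit and apply Lemma 2.7.

**(1) The formulas to be evaluated.** For a box $Q$ of level $j\ge J$ and $m<p_j$, put
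$$\Theta_{Q,m}=\sum_{x\in Q}\mu_x^j((z-c_Q)^m)\,\theta_x .$$
For $j=J$ this is $\sum_{x\in Q}(x-c_Q)^m\theta_x$. For $j>J$, the binomial theorem gives
$$\Theta_{Q,m}=\sum_{Q'\text{ child of }Q}\ \sum_{l\le m,\ l<p_{j-1}}\binom ml(c_{Q'}-c_Q)^{m-l}\,\Theta_{Q',l}.\tag{6}$$
By (2), twice the desired exponent is
$$\sum_{x,y\text{ near}}g(x,y)\theta_x\theta_y+\sum_{Q,Q'\text{ partners}}\ \sum_{m,l<p_j}\frac{(-1)^m\binom{m+l}{m}}{(c_Q-c_{Q'})^{m+l+1}}\,\Theta_{Q,m}\Theta_{Q',l}.\tag{7}$$
Here the pairs are ordered, and $j$ is the level of $Q$ and $Q'$.

**(2) Tracks.** For each $j\ge J$, choose $p_j$ residue classes modulo $s_j$, so that all the chosen classes, over all $j$, are disjoint subsets of $\mathbb Z$. This can be done inductively. The classes chosen before level $j$ form a union of classes modulo $s_j$, of density $\sum_{J\le i<j}p_i/s_i$. By (3), at least $p_j$ classes remain.

A box $Q$ of level $j$ meets exactly one row and one column whose coordinate lies in the $m$-th class of that level. Call them row $m$ and column $m$ of $Q$. Their intersection is the *port* of $(Q,m)$.

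**(3) Wires.** There are three kinds.

* **(a)** Whenever $\|x-y\|_\infty<2s_J$, carry $\theta_x$ from $x$ to $y$ along a shortest lattice path. This makes each near term of (7) available at $y$. It also makes each $\Theta_{Q,m}$ of level $J$ available at its port.
* **(b)** From the port of $(Q,m)$, carry $\Theta_{Q,m}$ along its row and column. Do this in all four directions, through $Q$ and the next five boxes of the same level.
* **(c)** If $Q$ has level $j>J$, run two chains of wires along column $m$, from the top and bottom of $Q$ to the port. The column crosses row $l$ of each child $Q'$ at a site where (b) supplies $\Theta_{Q',l}$. At that site, add the corresponding term of (6) to the value carried. The two chains together deliver $\Theta_{Q,m}$ to the port.

Place the term $\Theta_{Q,m}\Theta_{Q',l}$ of (7) at the intersection of row $m$ of $Q$ with column $l$ of $Q'$. By (5), both factors are available there. Multiply all terms by $\frac12$.

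The circuit is acyclic. The wires (a) come first, and within each successive level the wires (c) precede the wires (b).

**(4) Bond dimension.** Each row or column is a track for at most one level. An edge therefore carries at most eleven wires of kind (b) and one of kind (c). It carries at most $(4s_J)^4$ wires of kind (a). Thus $\chi\le12+(4s_J)^4$.

**(5) Restriction to $\Lambda_n$.** The square $\Lambda_n$ is a box of level $n$. Wires of kinds (b) and (c) belonging to $Q$ carry combinations of the $\theta_x$ with $x\in Q$. After restriction, a term of (7) therefore vanishes unless both of its boxes, or both of its sites, meet $\Lambda_n$.

Two partners which meet $\Lambda_n$ have level less than $n$, so they lie inside $\Lambda_n$. All wires used for their terms lie in the smallest rectangle containing both boxes, and hence in $\Lambda_n$. The same holds for near pairs. The output on $\Lambda_n$ is thus $\frac12\sum_{x,y\in\Lambda_n}\tilde g(x,y)\theta_x\theta_y$. ∎

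## 5. Comparison with the reference state

### 5.1 Lattice representatives

Put $t_k=10\sum_{i\ge k}\lambda^{p_i}$. Since $\lambda^{120}\le e^{-32}$, inequality (1) gives, for $k\ge2$,
$$t_k\le10\,e^{-31w(s_k)}\sum_{i\ge k}s_i^{-1}\le2e^{-31w(s_k)}\le1.\tag{8}$$

**Lemma 5.1.** *There are lattice sources $\alpha_x^j$, for $j\ge J$, with $\alpha_x^J=\delta_x$ and the following properties.*

1. *The source $\alpha_x^j$ is supported in $|z-c_j(x)|\le2s_j+1$.*
2. *We have $\alpha_x^j\equiv_{p_j}\mu_x^j$.*
3. *We have $\|\alpha_x^j\|_1\le2$, and $\|\alpha_x^j-\alpha_x^{j-1}\|_1\le10\lambda^{p_{j-1}}$ for $j>J$.*

*Proof.* The assertions hold for $j=J$. Suppose they hold up to $j-1$. Put
$$\beta=\mu_x^{j-1}-\alpha_x^{j-1},\qquad R=2s_j .$$
The source $\beta$ has size $(3,\,2s_{j-1}+1)$ about $c_{j-1}(x)$. Since
$$(2+\sqrt2)s_{j-1}+1\le\tfrac92s_{j-1}=\lambda R,$$
it has size $(3,\lambda R)$ about $c_j(x)$.

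For $m<p_j$, put $b_m=R^{-m}\beta((z-c_j(x))^m)$. These numbers vanish for $m<p_{j-1}$ and satisfy $|b_m|\le3\lambda^m$. Hence $\|b\|_2\le5\lambda^{p_{j-1}}$.

By (3), $R\ge10p_j$. Lemma 3.6 gives a lattice source $\sigma\equiv_{p_j}\beta$, supported within $R+1$ of $c_j(x)$, with $\|\sigma\|_1\le10\lambda^{p_{j-1}}$. Set $\alpha_x^j=\alpha_x^{j-1}+\sigma$. Then
$$\alpha_x^j\equiv_{p_j}\mu_x^{j-1}\equiv_{p_j}\mu_x^j,$$
and the support condition holds. Finally, $\|\alpha_x^j\|_1\le1+t_J\le2$. ∎

The sources $\alpha_x^j$ converge in $\ell^1$ to a sequence $\alpha_x$, and
$$\|\alpha_x-\alpha_x^k\|_1\le t_k .$$
Define a kernel $A$ by $A(y,x)=\alpha_x(y)$. Every column of $A$ has sum $1$, because $\alpha_x^j\equiv_1\delta_x$.

Since $|g|\le1$, the kernel $A^TgA$ is given by absolutely convergent sums. Put
$$E=\tilde g-A^TgA .$$
This kernel is antisymmetric.

**Proposition 5.2.** *There is an absolute constant $C$ such that*
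$$\|A-1\|_w+\|E\|_w\le C\,9^{-J}.$$

*Proof.* We first show that both $M=A-1$ and $M=E$ satisfy
$$|M(x,y)|\le8t_J\ \text{ for all }x,y,\qquad|M(x,y)|\le8t_k\ \text{ if }k\ge J\text{ and }|x-y|\ge9s_k.\tag{9}$$
For $A-1$, this holds because $\alpha_x^J=\delta_x$ and $\alpha_x^k$ is supported within $3s_k$ of $x$.

For $E$, write $g(\alpha,\alpha')=\sum_{u,v}\alpha(u)g(u,v)\alpha'(v)$. Then $(A^TgA)(x,y)=g(\alpha_x,\alpha_y)$, and
$$|g(\alpha_x,\alpha_y)-g(\alpha_x^k,\alpha_y^k)|\le4t_k.\tag{10}$$

Let $x,y$ be far, with $j=j(x,y)$. Since $2\rho_j\le\lambda\cdot2s_j$, Lemma 3.5 applies about $c_j(x)$ and $c_j(y)$, with $a=\rho_j$ and $M=1$. Together with Lemma 4.3, it gives
$$|\tilde g(x,y)-g(x,y)|\le8\lambda^{p_J},\qquad|\tilde g(x,y)-\langle\mu_x^k,\mu_y^k\rangle|\le8\lambda^{p_k}\quad(J\le k\le j).\tag{11}$$
For near pairs, $\tilde g=g$. Thus (10) with $k=J$ and the first part of (11) prove the first bound in (9).

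Now suppose $|x-y|\ge9s_k$. The pair is far, and $j(x,y)>k$ by (5). Also
$$|c_k(x)-c_k(y)|\ge9s_k-2\rho_k\ge\tfrac{15}2s_k .$$
Hence Lemma 3.5 applies about $c_k(x)$ and $c_k(y)$, with $a=2s_k+1$ and $M=2$. It gives
$$|\langle\mu_x^k,\mu_y^k\rangle-g(\alpha_x^k,\alpha_y^k)|\le32\lambda^{p_k}.$$
Combining this with (10) and (11), we obtain
$$|E(x,y)|\le4t_k+40\lambda^{p_k}\le8t_k .$$
This proves (9).

The disc $|z|<9s_{k+1}=27s_k$ contains at most $(55s_k)^2$ lattice points. On this disc, $w(|z|)\le27w(s_k)$ by subadditivity. Therefore
$$\|M\|_w\le\sum_{k\ge J}8t_k\,(55s_k)^2e^{27w(s_k)}.$$
By (1), $s_k^2\le e^{2w(s_k)}$. By (8), the $k$-th term is then at most a constant times $e^{-2w(s_k)}\le9^{-k}$. Summing over $k\ge J$ proves the proposition. ∎

### 5.2 The limiting projection

Take $J$ so large that $\|A-1\|_w<1/2$. For $0\le t\le1$, put $A_t=1+t(A-1)$ and define an operator on $\mathcal K$ by
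$$\mathcal T_t(a,b)=\big(A_t^{-1}a,\ A_t^Tb+tEA_t^{-1}a\big).$$
It is invertible in $\mathfrak B_w$. It preserves the form $B$, because $E$ is antisymmetric. Hence $V_t=\mathcal T_tV_0$ is Lagrangian. Let $P_t$ be its projection, and put $V=V_1$ and $P=P_1$.

**Proposition 5.3.** *For large $J$, the path $t\mapsto P_t$ is continuous in $\mathfrak B_w$. Moreover $\|P-P_0\|_w\to0$ as $J\to\infty$.*

*Proof.* The orthogonal projection onto $\mathcal T_tV_0$ is
$$P_t=\mathcal T_tP_0N_t^{-1}P_0\mathcal T_t^*,\qquad N_t=P_0\mathcal T_t^*\mathcal T_tP_0+1-P_0 .$$
By Proposition 3.2, $P_0\in\mathfrak B_w$. By Proposition 5.2, $\mathcal T_t\to1$ in $\mathfrak B_w$ as $J\to\infty$, uniformly in $t$. So $N_t\to1$ uniformly, and $N_t^{-1}$ is given by a Neumann series in $\mathfrak B_w$. Both assertions follow. ∎

**Lemma 5.4.** *The vectors $(a,\tilde ga)$, with $a\in\mathcal D$ finitely supported, form a dense subspace of $V$.*

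*Proof.* By (1), elements of $\mathfrak B_w$ act boundedly for the norm $\sum_x(1+|x|)|a_x|$. The operator $A$ also preserves $\sum_xa_x$. It is therefore a bounded automorphism of $\mathcal D$.

For $a\in\mathcal D$, the definition of $E$ gives
$$(a,\tilde ga)=\mathcal T_1(Aa,\,gAa).$$
By Lemma 3.3, this is a continuous map from $\mathcal D$ to $V$ with dense image. Finitely supported elements are dense in $\mathcal D$. ∎

**Proposition 5.5.** *The normalized states $\Psi_n$ converge to $\omega_P$ on local observables.*

*Proof.* The vector $\Psi_n$ is nonzero, since its vacuum coefficient is $1$. It is annihilated by
$$c_x-\sum_{y\in\Lambda_n}\tilde g(x,y)c_y^\dagger\qquad(x\in\Lambda_n).$$
It is therefore the Fock state of the subspace
$$V^{(n)}=\{(a,\mathbf 1_{\Lambda_n}\tilde ga):\operatorname{supp}a\subset\Lambda_n\},$$
which is Lagrangian in $\ell^2(\Lambda_n)^2$. Let $P^{(n)}$ be the projection of $\mathcal K$ onto $V^{(n)}$.

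Take $v=(a,\tilde ga)$ as in Lemma 5.4. For large $n$ we have $\mathbf 1_{\Lambda_n}v\in V^{(n)}$. Hence
$$P^{(n)}v=\mathbf 1_{\Lambda_n}v\longrightarrow v,\qquad P^{(n)}\Gamma v=0 .$$
The vectors $v$ and $\Gamma v$ span a dense subspace of $V\oplus\Gamma V=\mathcal K$. Thus $P^{(n)}\to P$ strongly. The two-point functions converge, and Wick's rule gives convergence on all local observables. ∎

**Proof of the Main Theorem and the Comparison Theorem.** Choose $J$ so large that (3) holds, Proposition 5.3 applies, and $\|P-P_0\|_w<\varepsilon$.

Propositions 4.4 and 5.5 give (1) of the Main Theorem. Proposition 5.3 gives (2), and Lemma 2.3 gives (3). The index is constant along the path $P_t$, so Proposition 3.2 gives (4). Finally, Lemma 2.3 shows that $H_{P_t}$ is the required path of gapped Hamiltonians. ∎

## 6. Examples

### 6.1 Chern insulators

**Corollary 6.1.** *For every integer $\nu$, there is a Gaussian PEPS of finite bond dimension with Chern number $\nu$ which satisfies (1)–(3) of the Main Theorem, with finitely many modes per site. There is also such a PEPS which conserves particle number and has Hall conductance $\nu e^2/h$.*

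*Proof.* Complex conjugation reverses the index, and stacking adds indices. This proves the first assertion. For the second, it suffices to treat one of $\nu=\pm1$.

Run two copies of the circuit of Proposition 4.4, on variables $\theta$ and $\theta'$. Replace each $q_v$ by its polarization. The output becomes $\sum\tilde g(x,y)\theta_x\theta'_y$.

Apply an on-site particle-hole transformation to the second species $d$. This does not change the bond dimension, and it gives
$$\exp\Big(\sum_{x,y\in\Lambda_n}\tilde g(x,y)c_x^\dagger d_y\Big)\prod_{y\in\Lambda_n}d_y^\dagger|0\rangle=\prod_{y\in\Lambda_n}\Big(d_y^\dagger+\sum_{x\in\Lambda_n}\tilde g(x,y)c_x^\dagger\Big)|0\rangle .$$
This is the Slater determinant with occupied space $V^{(n)}$. By the proof of Proposition 5.5, its Fermi projection converges strongly to $P$. The limit is the ground state of the gapped one-particle Hamiltonian $1-2P$, and its Hall conductance is $\nu(P)e^2/h$. ∎

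### 6.2 Schmidt rank

A chiral entanglement spectrum is often taken as a reason to expect unbounded Schmidt rank per unit length of a cut. Our states have bounded rank per unit length.

**Corollary 6.2.** *Let $X\subset\mathbb Z^2$ be finite, with $|\partial X|$ edges leaving it. The density matrix of $\omega_P$ on $X$ has rank at most $2^{\chi|\partial X|}$.*

*Proof.* For $\Psi_n$, the bound follows by cutting the network along $\partial X$. Rank is lower semicontinuous, so the bound passes to the limit. ∎

This is consistent with [LLMS]. Their hypothesis is the exact vanishing of certain combinations of entropies, which a bound on the rank does not imply.

## A. Two analytic lemmas

### A.1 Lemma 3.1: the Fourier transform of the Cauchy kernel

*Proof.* We use Ewald's splitting. Put
$$h(z)=\frac{1-e^{-|z|^2}}z,\qquad\varphi(k)=\frac{2\pi\,e^{-|k|^2/4}}{i\kappa}.$$
The function $h$ is smooth, with $h(0)=0$, and $\varphi\in L^1(\mathbb R^2)$.

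The operator $\partial_{\bar z}$ has symbol $i\kappa/2$. Both $h$ and the inverse Fourier transform of $\varphi$ solve $\partial_{\bar z}f=e^{-|z|^2}$, and both vanish at infinity. By Liouville's theorem they are equal. Hence the periodization
$$\sum_{G\in2\pi\mathbb Z^2}\varphi(k+G)\in L^1(\mathbb T^2)$$
has Fourier coefficients $h(x)$.

The remaining sequence $g(x,0)-h(x)$ has Gaussian decay, so its Fourier series is entire.

Near any real $k$, the terms of the periodization which are nonsingular at $k$ converge uniformly on a complex neighborhood. Their sum is therefore real analytic. At $k=0$, only the term $G=0$ is singular. It differs from $2\pi/(i\kappa)$ by a multiple of $(e^{-\kappa\bar\kappa/4}-1)/\kappa$, which is entire in $(k_1,k_2)$.

Finally, $\hat g$ is odd because $g(x,0)$ is odd. ∎

### A.2 Lemma 3.6: interpolation at lattice points

*Proof.* Let $\zeta=e^{2\pi i/p}$. For $0\le l<p$, choose a lattice point $z_l$ within distance $1$ of $c+R\zeta^l$. Write
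$$z_l-c=R\zeta^l(1+\epsilon_l),\qquad|\epsilon_l|\le1/R .$$
Consider the $p\times p$ matrices
$$F_{ml}=\zeta^{ml},\qquad W_{ml}=\zeta^{ml}(1+\epsilon_l)^m .$$
The matrix $F/\sqrt p$ is unitary, and
$$W-F=\sum_{t\ge1}\operatorname{diag}_m\binom mt\cdot F\cdot\operatorname{diag}_l(\epsilon_l^t).$$
Since $\binom mt\le p^t/t!$, we have
$$\|W-F\|\le\sqrt p\,(e^{p/R}-1)\le\sqrt p/2 .$$
Thus $W$ is invertible and $\|W^{-1}\|\le2/\sqrt p$.

Put $\sigma=\sum_l(W^{-1}b)_l\,\delta_{z_l}$. It has the required support and moments, and
$$\|\sigma\|_1\le\sqrt p\,\|W^{-1}b\|_2\le2\|b\|_2 .\qquad∎$$
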